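\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{coro}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{propos}[subsection]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\bow}{\mathsf B}

\begin{document}
\title[A prime and two squares]{A prime and two squares with irrational coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\alpha/\beta$ be Diophantine, for instance an algebraic irrational. If $\alpha\beta<0$, we solve $|\alpha m^2+\beta n^2-p-\eta|<\varepsilon$ for every $\eta$ and $\varepsilon>0$, with $p$ prime and $m,n\ll\sqrt p$. If $\alpha,\beta>0$, we show that all but $O(X^{o(1)})$, in fact all but $O(\log X)$, integers up to $X$ have the form $p+\lfloor\alpha m^2+\beta n^2\rfloor$.

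The proof combines an upper bound sieve with effective equidistribution of horocycles and an estimate for theta sums in the cusp.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\alpha$ and $\beta$ be nonzero real numbers, and put
\[
Q(m,n)=\alpha m^2+\beta n^2 .
\]
Here $m$ and $n$ are positive integers, and $p$ will always denote a prime. If $\alpha,\beta>0$, the numbers $Q(m,n)$ are the Dirichlet eigenvalues of a rectangle, and
\[
\#\{(m,n):Q(m,n)\le T\}\sim\tfrac{\pi}{4\sqrt{\alpha\beta}}\,T .
\]
They have bounded density, so the inequality
\begin{equation}\label{eq:problem}
|Q(m,n)\pm p-\eta|<\varepsilon
\end{equation}
is a binary additive problem. For $\alpha=\beta=1$ the corresponding equation was proposed by Hardy and Littlewood. It was solved by Hooley \cite{Hooley} under the generalized Riemann hypothesis, and then unconditionally by Linnik.

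\begin{thm}[\cite{Linnik}]
Every large integer is the sum of a prime and two squares.
\end{thm}

Both proofs write the number of representations by $m^2+n^2$ as a divisor sum. There is no such formula when $\alpha/\beta$ is irrational. The usual tool in that case is the method of Davenport and Heilbronn \cite{DH}. It handles, for example, a prime and three squares of primes \cite{LZ}, or a prime, a square, a cube and a fourth power \cite{GLZ}. In these problems the reciprocals of the exponents add up to more than $2$. In \eqref{eq:problem} they add up to exactly $2$, and even square root cancellation on the minor arcs would not suffice.

One can still bound the set of exceptional $\eta\le X$ by Bessel's inequality, as in \cite{BCP,PW}. With the standard pointwise bound for the quadratic sums, this gives measure $O(X^{1/2+o(1)})$ for algebraic irrational $\alpha/\beta$. Recent results on a prime and one square \cite{GMPP,Zhao} allow more exceptions than there are numbers $\lfloor\beta n^2\rfloor$, so they do not apply to \eqref{eq:problem}.

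\medskip

We solve \eqref{eq:problem} for indefinite $Q$, and for definite $Q$ we show that the exceptional set has bounded measure in each dyadic interval. Throughout the paper we assume that there are $A\ge2$ and $c_0>0$ with
\begin{equation}\label{eq:dioph}
|q\alpha/\beta-a|\ge c_0\,q^{-A}\qquad\text{for all integers $a$ and $q\ge1$.}
\end{equation}
By Roth's theorem, every algebraic irrational ratio satisfies this with $A=2$. Nothing is assumed about $\alpha$ and $\beta$ separately.

\begin{thm}\label{thm:indef}
Let $\alpha\beta<0$ and $\varepsilon>0$. For all large $T$ and all real $\eta$ with $|\eta|\le T$, the inequality
\[
|\alpha m^2+\beta n^2-p-\eta|<\varepsilon
\]
has $\gg T/\log T$ solutions with $T<p\le2T$ and $m,n\ll\sqrt T$. The implied constants depend only on $\alpha$, $\beta$ and $\varepsilon$.
\end{thm}

If $Q$ takes arbitrarily small positive values, multiples of the corresponding vectors give solutions, but with no such bound on $m$ and $n$. For a form like $m^2-(1+\sqrt2)^2n^2$ this argument gives no solutions at all.

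\begin{thm}\label{thm:def}
Let $\alpha,\beta>0$. There are $K,\delta>0$, depending only on $A$, such that for large $X$ each of the following sets has measure at most $K\sqrt{\alpha\beta}$:
\begin{enumerate}
\item the set of $\eta\in[X,2X]$ for which $|Q(m,n)+p-\eta|<X^{-\delta}$ has no solution;
\item the set of $\eta\in[-X,X]$ for which $|Q(m,n)-p-\eta|<X^{-\delta}$ has no solution with $2X<p\le4X$.
\end{enumerate}
\end{thm}

\begin{coro}\label{cor:int}
Let $\alpha,\beta>0$.
\begin{enumerate}
\item All but $O(\log X)$ positive integers up to $X$ have the form $p+\lfloor\alpha m^2+\beta n^2\rfloor$.
\item For all but at most $2K\sqrt{\alpha\beta}$ integers $h$, there are infinitely many primes of the form $\lfloor\alpha m^2+\beta n^2\rfloor-h$.
\end{enumerate}
If $2K\sqrt{\alpha\beta}<1$, then (1) has only finitely many exceptions and (2) has none.
\end{coro}

We are not able to remove the exceptions for every definite form. In particular, we do not prove that $m^2+\lfloor\sqrt2n^2\rfloor$ is prime infinitely often. There are no exceptions, however, if the prime is replaced by a product of exactly two primes, one of them bounded.

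\begin{thm}\label{thm:parity}
Let $\alpha,\beta>0$.
\begin{enumerate}
\item For every $\varepsilon>0$ there is a finite set $\mathcal L$ of primes with the following properties. For all large $\eta$, the inequality $|Q(m,n)+\ell p-\eta|<\varepsilon$ has a solution with $\ell\in\mathcal L$. For all real $\eta$, the inequality $|Q(m,n)-\ell p-\eta|<\varepsilon$ has infinitely many solutions with $\ell\in\mathcal L$.
\item Uniformly over multiplicative functions $f$ with $|f|\le1$,
\[
\sum_{1\le Q(m,n)\le T}f\bigl(\lfloor Q(m,n)\rfloor\bigr)=\frac{\pi}{4\sqrt{\alpha\beta}}\sum_{k\le T}f(k)+o(T).
\]
\end{enumerate}
\end{thm}

By part (2), the M\"obius and Liouville functions have mean zero on the integer parts of the eigenvalues, and the largest prime factor of these integers follows Dickman's law.

\medskip

All of these results come from one estimate for the pair correlation of the values of $Q$ along arithmetic progressions. Let $W\ge0$ be a finite sum of products $f_1(s)f_2(t)$, with real $f_i\in C_c^\infty(0,\infty)$. Let $\rho\in C_c^\infty(\R)$ be the density of the image of $W\,ds\,dt$ under $Q$. Let $w\ge0$ be smooth, supported in $(-1,1)$, with integral $1$, and put $w_\varepsilon(y)=\varepsilon^{-1}w(y/\varepsilon)$. Define
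\begin{align*}
N(y)&=\sum_{m,n}W\Bigl(\frac m{\sqrt T},\frac n{\sqrt T}\Bigr)\,w_\varepsilon\bigl(y-Q(m,n)\bigr),\\
N^\flat(y)&=N(y)-\int\rho(y'/T)\,w_\varepsilon(y-y')\,dy'.
\end{align*}

\begin{thm}\label{thm:corr}
There is $\delta=\delta(A)>0$ with the following property. Let $\Omega\subset(0,\infty)$ be compact, and let $T^{-\delta}\le\varepsilon\le1$. Let $d_1,d_2\le T^\delta$ be positive integers with $d_2/d_1\in\Omega$, and suppose that $d_2/d_1$ is either $1$ or not the square of a rational number. Then, uniformly in $y_1,y_2\in\R$,
\begin{multline*}
\sum_{k\in\Z}N^\flat(d_1k+y_1)\,N^\flat(d_2k+y_2)\\
=\one_{d_1=d_2}\,\frac T{d_1}\,\norm W_2^2\int w_\varepsilon(y+y_1)w_\varepsilon(y+y_2)\,dy+O(T^{1-10\delta}).
\end{multline*}
The implied constant depends only on $\alpha,\beta,W,w$ and $\Omega$.
\end{thm}

The pair correlation of the spectrum of a Diophantine flat torus was determined by Eskin, Margulis and Mozes \cite{EMM}. Lindenstrauss, Mohammadi and Wang \cite{LMW-torus} obtained a power saving error term. Those theorems see only the difference of two values, and their proofs use the orthogonal group of that difference. The condition that one value lies near $d\Z$ is not preserved by this group. We therefore use theta sums, as Marklof \cite{Marklof} did for inhomogeneous forms. The division of the problem into a bulk and a cusp estimate is the same as in these papers.

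The theta sums give an expanding horocycle in a product of four copies of a modular quotient. For two copies we apply the effective equidistribution theorem of \cite{LMW}. An extension to any number of copies has been announced, with an outline of the proof, in \cite{LMY}; we do not use it. What we need beyond two copies is proved in Proposition~\ref{prop:drift}. That proof is a quantitative version of Ratner's shearing argument \cite{Ratner}, together with short horocycle averages as in Venkatesh \cite{Venkatesh}.

To pass from Theorem~\ref{thm:corr} to primes, we apply Bessel's inequality with respect to a sieve weight that majorizes the primes, in the spirit of \cite{RR}. Part (2) of Theorem~\ref{thm:parity} uses the orthogonality criterion of K\'atai \cite{Katai}; see also \cite{BSZ}.

\section{Notation and preliminaries}\label{sec:notation}

We write $e(x)=e^{2\pi ix}$ and $\hat f(x)=\int f(y)e(xy)\,dy$. The letters $C$ and $\kappa$ denote positive absolute constants, large and small respectively, which may change between occurrences. Implied constants may depend on $\alpha$, $\beta$, the weights, fixed compact subsets of $(0,\infty)$, and the exponent $\epsilon$ in a factor $T^\epsilon$. The parameter $T$ is large. A quantity is \emph{negligible} if it is $O(T^{-100})$.

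Let $G=\SL_2(\R)$, $\Gamma=\Gamma_1(4)$ and $\mathsf X=G/\Gamma$. Put
\[
u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad a(c)=\begin{pmatrix}c^{1/2}&0\\0&c^{-1/2}\end{pmatrix},
\]
so that $a(c)u_ta(c)^{-1}=u_{ct}$. Let $\tilde G$ be the connected double cover of $G$. We use the same symbols for the lifts of these one-parameter groups.

Integrals over quotients of $G$ and $\tilde G$ are taken with respect to the invariant probability measure. For a smooth function $\varphi$ on such a quotient, $\norm\varphi$ is the sum of the supremum norms of its derivatives for the left action, up to a fixed large order. Thus $\norm{\varphi(u_t\,\cdot)}\ll(1+|t|)^C\norm\varphi$.

\subsection{The height function}
For $g\in G$ put
\[
\hgt(g)=\max\{|gv|^{-2}:v\in\Z^2\setminus\{0\}\}.
\]
This defines a function on every cover of $G/\SL_2(\Z)$. We abbreviate
\begin{equation}\label{eq:height}
\hgt_T(x)=\hgt(a(T)u_x)=\max_{(a,q)\ne0}\bigl(T(qx-a)^2+q^2/T\bigr)^{-1}.
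\end{equation}
Then $1\ll\hgt_T(x)\le T$, and the maximum is attained at a coprime pair with $q\ge1$. Summing over the fractions $a/q$ gives, for every interval $I$ of bounded length,
\begin{equation}\label{eq:nondiv}
|\{x\in I:\hgt_T(x)>H\}|\ll H^{-1}.
\end{equation}
For $H\ge2$, fix a smooth function $\chi_H:G/\SL_2(\Z)\to[0,1]$ which is $1$ where $\hgt\le H$, is $0$ where $\hgt\ge4H$, and has $\norm{\chi_H}\ll1$.

\subsection{Theta sums}
We recall some standard facts; see \cite{LV}, \cite[\S\S3--4]{Marklof} and \cite{Shimura}. The Weil representation $\omega$ of $\tilde G$ on Schwartz functions on $\R$ satisfies
\[
\omega(u_t)f(y)=e(-ty^2)f(y),\qquad\omega(a(c))f(y)=c^{1/4}f(c^{1/2}y).
\]
The function $\Theta_f(g)=\sum_{n\in\Z}(\omega(g^{-1})f)(n)$ is right invariant under a subgroup $\tilde\Gamma\subset\tilde G$ which projects isomorphically onto $\Gamma$. The space $\tilde{\mathsf X}=\tilde G/\tilde\Gamma$ is a double cover of $\mathsf X$. The function $\Theta_f$ is \emph{odd}, meaning that it changes sign under the deck transformation. It is $O_f(\hgt^{1/4})$, and so are its derivatives. Finally,
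\begin{equation}\label{eq:theta}
S_f(x):=\sum_nf(n/\sqrt T)\,e(xn^2)=T^{1/4}\Theta_f(a(T)u_x)\ll\bigl(T\hgt_T(x)\bigr)^{1/4}.
\end{equation}
We put $\Theta_f^H=\chi_H\Theta_f$, so that $\norm{\Theta_f^H}\ll H^{1/4}$, and $S_f^H(x)=T^{1/4}\Theta^H_f(a(T)u_x)$.

Let $\sigma=d_2/d_1$. Conjugation by $a(\sigma)$ changes the theta multiplier by a quadratic character modulo $4d_1d_2$. Hence
\begin{equation}\label{eq:level}
g\mapsto\Theta_f\bigl(ga(\sigma)^{-1}\bigr)\overline{\Theta_{f'}(g)}\quad\text{is a function on }G/\Gamma(4d_1d_2),
\end{equation}
where $\Gamma(\cdot)$ is the principal congruence subgroup.

\begin{lemma}\label{lem:mixing}
Let $\varphi$ be either a smooth function of mean zero on a congruence quotient of $G$, or a smooth odd function on $\tilde{\mathsf X}$. Then, with an absolute implied constant,
\[
\Bigl|\int\varphi(u_ty)\overline{\varphi(y)}\,dy\Bigr|\ll\norm\varphi^2(1+|t|)^{-1/4}.
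\]
\end{lemma}

\begin{proof}
In the first case this follows from Selberg's bound $\lambda_1\ge3/16$ \cite{Selberg} and the decay of matrix coefficients \cite{CHH}.

In the second case, a lift of $-1\in G$ has order $4$ and is central. It splits the odd functions into two orthogonal subrepresentations, on which it acts by $i$ and by $-i$. If $\pi$ is one of them, then $\pi\otimes\pi$ is a unitary representation of $G$ in which $-1$ acts by $-1$. By Bargmann's classification such a representation is tempered. Applying \cite{CHH} to $\varphi\otimes\varphi$, for $\varphi\in\pi$, bounds the square of the integral by $O(\norm\varphi^4(1+|t|)^{-1/2})$.
\end{proof}

\section{Theta integrals and correlations in progressions}\label{sec:corr}

In this section we state our main estimate for theta sums and deduce Theorem~\ref{thm:corr} from it. Put
\[
F(x)=\sum_{m,n}W\Bigl(\frac m{\sqrt T},\frac n{\sqrt T}\Bigr)e(xQ(m,n)),\qquad F^\flat(x)=F(x)-T\hat\rho(Tx).
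\]
The Fourier transform of $N^\flat$ is $F^\flat\hat w_\varepsilon$.

\begin{thm}\label{thm:integral}
There is $\delta_0=\delta_0(A)>0$ such that the following holds with $P=T^{\delta_0}$. Let $\Omega\subset(0,\infty)$ be compact. Let $\sigma\in\Omega$ and $b$ be rational numbers whose numerators and denominators are at most $P$ in absolute value, and suppose that $\sigma$ is $1$ or not a square. Let $\psi\in C^1(\R)$ be supported in $[-P,P]$, with $|\psi|,|\psi'|\le1$. Then, uniformly in $h\in\R$,
\begin{multline*}
\int\psi(x)\,F^\flat(\sigma x+b)\,\overline{F^\flat(x)}\,e(hx)\,dx\\
=\one_{\sigma=1,\,b=0}\;T\,\norm W_2^2\,\hat\psi(h)+O(TP^{-10}).
\end{multline*}
\end{thm}

This is proved in \S\ref{sec:final}, using \S\ref{sec:equi} and \S\ref{sec:cusp}.

\begin{proof}[Proof of Theorem~\ref{thm:corr}]
Take $\delta=\delta_0/4$, and put $\sigma=d_2/d_1$ and $b_j=j/d_1$. By Poisson summation and Fourier inversion, the sum in the theorem equals
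\[
\frac1{d_1}\sum_{j\in\Z}e(-y_1b_j)\int\psi_j(x)\,F^\flat(\sigma x+b_j)\,\overline{F^\flat(x)}\,e\bigl((y_2-\sigma y_1)x\bigr)\,dx,
\]
where $\psi_j(x)=\hat w_\varepsilon(\sigma x+b_j)\overline{\hat w_\varepsilon(x)}$.

We have $F^\flat\ll T$, and $\hat w_\varepsilon(x)=\hat w(\varepsilon x)$ decays rapidly beyond $|x|=T^\delta$. With negligible error we may therefore cut off smoothly to $|x|\le T^{2\delta}$, and keep only the terms with $|j|\ll T^{3\delta}$. The resulting weights and their derivatives are $O(1)$, so Theorem~\ref{thm:integral} applies to each term. The errors add up to $O(T^{1-37\delta})$.

A main term occurs only if $d_1=d_2$ and $j=0$. It has the stated form because
\[
\int|\hat w_\varepsilon(x)|^2e((y_2-y_1)x)\,dx=\int w_\varepsilon(y+y_1)w_\varepsilon(y+y_2)\,dy.\qedhere
\]
\end{proof}

\section{Proofs of Theorems~\ref{thm:indef}, \ref{thm:def} and \ref{thm:parity}}\label{sec:main}

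In this section $\delta$ is as in Theorem~\ref{thm:corr}, and $T^{-\delta}\le\varepsilon\le1$.

\subsection{The choice of weight}\label{sec:weight}
We choose a compact region $\mathsf D\subset(0,\infty)^2$ and an interval $J$ such that $Q$ maps Lebesgue measure on $\mathsf D$ to a constant density $\rho_0$ on $J$. Use the coordinates $s'=|\alpha|^{1/2}s$ and $t'=|\beta|^{1/2}t$.

If $\alpha\beta>0$, let $\mathsf D$ be given by $\frac1{10}\le|Q|\le10$ and $\frac\pi8\le\arg(s'+it')\le\frac{3\pi}8$. Then $J=\pm[\frac1{10},10]$, with the sign of $Q$, and
\[
\rho_0=\tfrac\pi8(\alpha\beta)^{-1/2}.
\]
If $\alpha\beta<0$, let $\mathsf D$ be given by $|Q|\le10$ and $5\le s'+t'\le U$. Then $J=[-10,10]$ and
\[
\rho_0=\tfrac12|\alpha\beta|^{-1/2}\log(U/5).
\]
In this case $\rho_0$ can be made as large as we like by the choice of $U$.

In both cases $\mathsf D$ has area at most $20\rho_0$. Let $W$ be the sum of those members of a fine product partition of unity whose supports meet $\mathsf D$. Then
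\begin{equation}\label{eq:W}
\rho\ge\rho_0\ \text{ on }J,\qquad\norm W_2^2\le40\rho_0 .
\end{equation}

\subsection{The exceptional set}
Fix $L\ge1$ and a nonempty set $\mathcal L$ of integers in $[L,2L]$, no two of which have a square ratio. Let $\mathcal P$ be the set of primes in $(T/L,2T/L]$. Thus $\ell p\in(T,4T]$ for $\ell\in\mathcal L$ and $p\in\mathcal P$. Call $\eta$ \emph{exceptional} if $[T+\eta-1,\,4T+\eta+1]\subset TJ$ and
\[
\sum_{\ell\in\mathcal L}\sum_{p\in\mathcal P}N(\ell p+\eta)\le\tfrac12\rho_0|\mathcal L||\mathcal P| .
\]

\begin{lemma}\label{lem:bessel}
For large $T$, the exceptional $\eta$ have measure at most $K_1/(\rho_0|\mathcal L|)$, where $K_1$ depends only on $A$.
\end{lemma}

\begin{proof}
It is enough to bound the measure of a measurable set $\mathcal E$ of exceptional numbers with $|\mathcal E|\le T^\delta$. Put
\[
V(k)=\sum_{\ell\in\mathcal L}\int_{\mathcal E}N^\flat(\ell k+\eta)\,d\eta .
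\]
By \eqref{eq:W} and the definition of an exceptional number,
\begin{equation}\label{eq:lower}
\sum_{p\in\mathcal P}V(p)\le-\tfrac12\rho_0|\mathcal L||\mathcal P||\mathcal E| .
\end{equation}

Let $D=T^{\delta/3}$. Selberg's sieve \cite[Ch.~3]{HR} gives a function $\nu(k)=\sum_{d\mid k}\nu_d\ge0$ which equals $1$ at every prime larger than $D$. The coefficients $\nu_d$ vanish for $d>D^2$ and satisfy
\[
\sum_d|\nu_d|\le D^2,\qquad 0\le\sum_d\frac{\nu_d}d\le\frac1{\log D}.
\]
Expand $\sum_k\nu(k)V(k)^2=\sum_d\nu_d\sum_kV(dk)^2$, and apply Theorem~\ref{thm:corr} with $(d_1,d_2)=(\ell d,\ell'd)$ and $(y_1,y_2)=(\eta,\eta')$. Only $\ell=\ell'$ gives a main term. The integral of $\int w_\varepsilon(y+\eta)w_\varepsilon(y+\eta')\,dy$ over $\eta,\eta'\in\mathcal E$ is at most $|\mathcal E|$. Hence
\[
\sum_{p\in\mathcal P}V(p)^2\le\sum_k\nu(k)V(k)^2\le\frac{|\mathcal L|\,T\,\norm W_2^2\,|\mathcal E|}{L\log D}+O\bigl(|\mathcal E|\,T^{1-8\delta}\bigr).
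\]
Since $|\mathcal P|\sim T/(L\log T)$, the right side is at most $160\,\delta^{-1}\rho_0|\mathcal L||\mathcal P||\mathcal E|$ for large $T$. By \eqref{eq:lower} and the Cauchy--Schwarz inequality, the lemma holds with $K_1=640/\delta$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:indef}}
We may assume $\varepsilon\le1$. Take $L=1$ and $\mathcal L=\{1\}$, and define $N$ with $\varepsilon/2$ in place of $\varepsilon$. Choose $U$ so that $K_1/\rho_0<\varepsilon$.

Let $|\eta|\le T$. By Lemma~\ref{lem:bessel}, some $\eta'$ with $|\eta'-\eta|\le\varepsilon/2$ is not exceptional. As $[T+\eta'-1,4T+\eta'+1]\subset TJ$, this means that $\sum_{p\in\mathcal P}N(p+\eta')\gg T/\log T$. Every triple $(m,n,p)$ counted in this sum has bounded weight, satisfies $m,n\ll\sqrt T$, and solves the inequality. \qed

\subsection*{Proof of Theorem~\ref{thm:def} and Corollary~\ref{cor:int}}
Take $L=1$, $\mathcal L=\{1\}$ and $\varepsilon=T^{-\delta}$. For part (2) of the theorem put $T=2X$. If $|\eta|\le X$ and $|Q(m,n)-p-\eta|<\varepsilon$ has no solution with $p\in\mathcal P$, then $\eta$ is exceptional.

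For part (1) put $T=X/5$ and work with the form $-Q$. If $\eta\in[5T,10T]$ and $|Q(m,n)+p-\eta|<\varepsilon$ has no solution, then $-\eta$ is exceptional. The theorem follows from Lemma~\ref{lem:bessel}, with $K=8K_1/\pi$ and with $\delta/2$ in place of $\delta$.

If a large integer $k$ is not of the form $p+\lfloor Q(m,n)\rfloor$, then the inequality in part (1) has no solution for $\eta\in[k+\frac14,k+\frac34]$. If $\lfloor Q(m,n)\rfloor-h$ is prime only finitely often, then $[h+\frac14,h+\frac34]$ lies in the set of part (2) for all large $X$. These intervals are disjoint and have length $\frac12$, which gives the corollary. \qed

\subsection*{Proof of Theorem~\ref{thm:parity}}
For part (1), assume $\varepsilon\le1$ and define $N$ with $\varepsilon/2$. Let $\mathcal L$ be the set of primes in $[L,2L]$, with $L$ so large that $K_1/(\rho_0|\mathcal L|)<\varepsilon$. Then every real number is within $\varepsilon/2$ of a number that is not exceptional. The first assertion follows by applying this to $-Q$ and $-\eta$, with $T=\eta/7$. The second follows by applying it to $Q$ and $\eta$, and letting $T\to\infty$.

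For part (2), let $W$ and $w$ be any weights as in Theorem~\ref{thm:corr}, and take $\varepsilon=1$. Then $N^\flat$ is supported on numbers of size $\asymp T$. We first show that
\begin{equation}\label{eq:katai}
\sum_kf(k)N^\flat(k)=o(T)\qquad\text{uniformly in }f .
\end{equation}
Fix a finite set $\mathcal L$ of primes, and put $\Lambda=\sum_{\ell\in\mathcal L}1/\ell$; we assume $\Lambda\ge1$. For fixed $d$ and large $T$, Theorem~\ref{thm:corr} gives $\sum_kN^\flat(dk)^2\ll T/d$. By the Tur\'an--Kubilius inequality and the case $d=1$, the sum in \eqref{eq:katai} is
\[
\frac1\Lambda\sum_{\ell\in\mathcal L}\sum_kf(\ell k)N^\flat(\ell k)+O(T\Lambda^{-1/2}).
\]
By the case $d=\ell^2$, replacing $f(\ell k)$ with $f(\ell)f(k)$ costs $O(T/\Lambda)$. Next, Theorem~\ref{thm:corr} gives
\[
\Bigl|\sum_kf(k)\sum_\ell f(\ell)N^\flat(\ell k)\Bigr|^2\ll T\sum_{\ell,\ell'}\Bigl|\sum_kN^\flat(\ell k)N^\flat(\ell'k)\Bigr|\ll T^2\Lambda .
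\]
So for large $T$ the sum in \eqref{eq:katai} is $O(T\Lambda^{-1/2})$, with a constant independent of $\mathcal L$ and $f$. Since $\Lambda$ can be arbitrarily large, \eqref{eq:katai} follows. Thus
\begin{equation}\label{eq:smoothf}
\sum_kf(k)N(k)=\sum_kf(k)\rho(k/T)+o(T).
\end{equation}

It remains to remove the weights. Let $\theta>0$ be small. Choose $W\le\one_{\{Q\le1\}}$ whose integral is within $\theta$ of the area of the quarter ellipse. Choose $w$ with $(1-\theta)w\le\one_{(-1,0]}$. Then, for every $k$,
\[
(1-\theta)N(k)\le\#\{(m,n):Q(m,n)\le T,\ \lfloor Q(m,n)\rfloor=k\}.
\]
By \eqref{eq:smoothf} with $f=1$, the sum over $k$ of the difference between the two sides is $O(\theta T)$. Also, $\rho$ is within $\theta$ of $\frac\pi{4\sqrt{\alpha\beta}}\one_{[0,1]}$ in $L^1$. Letting $\theta\to0$ completes the proof. \qed

\section{Equidistribution of expanding horocycles}\label{sec:equi}

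To an affine map $l(x)=cx+b$, with $c$ in a fixed compact subset of $(0,\infty)$, we attach the element $z_l=a(c)^{-1}u_b$. It satisfies
\begin{equation}\label{eq:zl}
a(T)u_{l(x)}=a(c)\,a(T)u_xz_l .
\end{equation}
We regard $z_l$ as a point of whichever quotient is being considered. Let $2\le E\le T$. We call $(l_1,\dots,l_k)$ \emph{$E$-equidistributed} if, for all smooth functions $\varphi_i$ on $\mathsf X$,
\[
\Bigl|\int_0^1\prod_i\varphi_i(a(T)u_xz_{l_i})\,dx-\prod_i\int\varphi_i\Bigr|\le E^{-1}\prod_i\norm{\varphi_i}.
\]

We quote the following theorem for the lattice $\Gamma\times\Gamma$. The group $G$ acts diagonally on $\mathsf X^2$.

\begin{thm}[{\cite[Thm.~1.1]{LMW}}]\label{thm:LMW}
There are $C_1,\kappa_1>0$ and a Sobolev norm $\mathcal S$ with the following property. Let $z\in\mathsf X^2$, let $R$ be large in terms of the injectivity radius at $z$, and let $T\ge R^{C_1}$. Then either
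\[
\Bigl|\int_0^1\varphi(a(T)u_xz)\,dx-\int\varphi\Bigr|\le\mathcal S(\varphi)R^{-\kappa_1}\qquad\text{for all }\varphi\in C_c^\infty(\mathsf X^2),
\]
or $z$ is within distance $(R\log T)^{C_1}T^{-1}$ of a periodic $G$-orbit of volume at most $R$.
\end{thm}

As in \cite[\S7]{LMW-torus}, the second alternative produces a rational approximation.

\begin{lemma}\label{lem:pair}
Let $R$ be a fixed, sufficiently small, positive power of $T$. Let $l_1,l_2$ have constant terms of size at most $R$, and write $l_1=\sigma l_2+\tau$. Then either $(l_1,l_2)$ is $R^\kappa$-equidistributed, or there is a positive integer $q\le R$ such that $\sigma$ and $\tau$ both lie within $R^C/T$ of $q^{-1}\Z$.
\end{lemma}

\begin{proof}
Adding an integer to $l_i$ does not change the point $z_{l_i}\in\mathsf X$. Reducing the constant terms modulo $1$ changes $\tau$ by $n_1+n_2\sigma$ with integers $n_i\ll R$, which only affects $C$. So we may assume that the $z_{l_i}$ lie in a fixed compact subset of $G$. Apply Theorem~\ref{thm:LMW}.

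In the first alternative, take $\varphi=\chi_H\varphi_1\otimes\chi_H\varphi_2$. Its Sobolev norm is $\ll H^C\norm{\varphi_1}\norm{\varphi_2}$. By \eqref{eq:nondiv}, removing the cutoffs costs $O(H^{-1}\norm{\varphi_1}\norm{\varphi_2})$. Taking $H$ to be a small power of $R$ gives the equidistribution.

In the second alternative, put $\Delta=(R\log T)^{C_1}T^{-1}$. There are $h_i\in G$ within $O(\Delta)$ of $z_{l_i}$ such that the orbit of $(h_1\Gamma,h_2\Gamma)$ is periodic, of volume at most $R$. Then $\gamma=h_1^{-1}h_2$ commensurates $\Gamma$. Hence $\gamma=M/\sqrt{\det M}$ for a primitive integer matrix $M$, and
\[
\det M\le[\SL_2(\Z):\SL_2(\Z)\cap\gamma\SL_2(\Z)\gamma^{-1}]\ll R .
\]
On the other hand, $\gamma$ is within $O(\Delta)$ of
\[
z_{l_1}^{-1}z_{l_2}=\begin{pmatrix}\sigma^{1/2}&-\tau\sigma^{-1/2}\\0&\sigma^{-1/2}\end{pmatrix}.
\]
So $\sigma=M_{11}/M_{22}+O(\Delta)$ and $\tau=-M_{12}/M_{22}+O(\Delta)$, where $1\le M_{22}\ll\sqrt R$.
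\end{proof}

Our integrals contain a factor $e(hx)$ with no restriction on $h$. We handle it by averaging over short pieces of the orbit. Let $|\psi|,|\psi'|,|f|\le1$ on $\R$, and let $1\le L\le T$. Translating $x$ by $v/T$ and averaging over $v\in[0,L]$ gives
\begin{equation}\label{eq:short}
\int_0^1\psi(x)f(Tx)e(hx)\,dx\ll\frac1T\int_0^T\mathcal A(t)\,dt+\frac LT,
\end{equation}
where
\[
\mathcal A(t)=\Bigl|\frac1L\int_0^Lf(t+v)\,e(hv/T)\,dv\Bigr|.
\]
In the rest of this section $\psi$ is as above and $h\in\R$ is arbitrary. Note that $a(T)u_xz=u_ta(T)z$ for $t=Tx$.

\begin{lemma}\label{lem:cover}
Let $(l_1,l_2)$ be $E$-equidistributed. Let $\varphi_1,\varphi_2$ be smooth functions on a congruence cover of $\mathsf X$ of degree $B$, and suppose that one of them has mean zero. Then
\[
\int_0^1\psi(x)e(hx)\prod_{i=1}^2\varphi_i(a(T)u_xz_{l_i})\,dx\ll BE^{-\kappa}\norm{\varphi_1}\norm{\varphi_2}.
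\]
\end{lemma}

\begin{proof}
Assume $\norm{\varphi_i}=1$, and use \eqref{eq:short} with $f(t)=\prod_i\varphi_i(u_ta(T)z_{l_i})$. Then $\mathcal A(t)^2$ is a value of a nonnegative function on the square of the cover. Bound it by the sum of this function over the fiber above the corresponding point of $\mathsf X^2$. That sum is an average over $v,v'\in[0,L]$ of unimodular multiples of $\phi_1\otimes\phi_2$, where
\[
\phi_i(z)=\sum_{y\text{ above }z}\varphi_i(u_vy)\overline{\varphi_i(u_{v'}y)} .
\]
We have $\norm{\phi_i}\ll BL^C$, and $\int\phi_1\int\phi_2\ll B^2(1+|v-v'|)^{-1/4}$ by Lemma~\ref{lem:mixing}. So the mean of $\mathcal A^2$ on $[0,T]$ is $\ll B^2(L^{-1/4}+L^C/E)$. Take $L$ to be a small power of $E$.
\end{proof}

The next proposition allows one more factor, about whose position nothing is assumed.

\begin{propos}\label{prop:drift}
Let $k\in\{2,3\}$, and let $(l_1,\dots,l_k)$ be $E$-equidistributed. For $1\le i\le k$, let $\varphi_i$ be a smooth function of mean zero on $\mathsf X$ or a smooth odd function on $\tilde{\mathsf X}$. Let $l_0$ be arbitrary, and let $\varphi_0$ be a smooth function on $\tilde G/\Gamma'$, where $\Gamma'\subset\tilde\Gamma$ has index $B$. Then
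\[
\int_0^1\psi(x)e(hx)\prod_{i=0}^k\varphi_i(a(T)u_xz_{l_i})\,dx\ll BE^{-\kappa}\prod_{i=0}^k\norm{\varphi_i}.
\]
\end{propos}

The idea is as follows. One factor has about $R^3$ distinguishable orbit segments of length $R$, while factors $1,\dots,k$ together exhibit at least $R^6$. Many segments therefore agree in factor $0$ and drift apart in another factor. The drift is along the flow, and it makes the corresponding values of $\varphi_1\cdots\varphi_k$ almost orthogonal. They cannot all correlate with the same values of $\varphi_0$.

\begin{proof}
Assume $\norm{\varphi_i}=1$. Let $M=E^{\kappa_2}$, where the absolute constant $\kappa_2$ is chosen last. It will be so small that every fixed power of $M$ occurring below is less than $E$, and hence less than $T$. We may assume that $M$ is large and $B\le M$, since otherwise the claim is trivial.

Put $y_i(t)=u_ta(T)z_{l_i}$. This is a point of $\tilde G/\Gamma'$ for $i=0$, and of $\tilde{\mathsf X}$ for $i\ge1$. Put
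\[
\Psi(t)=\prod_{i=1}^k\varphi_i(y_i(t)),
\]
and define $\mathcal A$ as in \eqref{eq:short} with $f(t)=\varphi_0(y_0(t))\Psi(t)$. We will choose $L$ to be a power of $M$ and show that $\mathcal A$ has mean $O(M^{-1/16})$ on $[0,T]$. This implies the proposition.

\smallskip
\emph{Step 1: good times.} For $\tau\in\R^k$ put $\phi_{i,\tau}(y)=\varphi_i(y)\overline{\varphi_i(u_{\tau_i}y)}$. This is a function on $\mathsf X$, also when $\varphi_i$ is odd. Call $t$ \emph{good} if
\[
\Bigl|\frac1L\int_0^L\prod_{i=1}^k\phi_{i,\tau}(y_i(t+v))\,dv-\prod_{i=1}^k\int\phi_{i,\tau}\Bigr|\le\frac1M\qquad\text{whenever }|\tau|\le M^{21}.
\]
Fix $\tau$ and expand the mean square of the left side over $t\in[0,T]$. By $E$-equidistribution and Lemma~\ref{lem:mixing}, it is $\ll M^CL^{-1/4}+(ML)^C/E$. The left side is $O(1)$-Lipschitz in $\tau$, so it is enough to consider $M^C$ values of $\tau$. We now fix $L$ to be a large power of $M$. By Chebyshev's inequality, all $t\in[0,T]$ outside a set of measure $O(T/M)$ are good.

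\smallskip
\emph{Step 2: a sequence of partitions.} Put $\lambda=M^7$ and $R_j=\lambda^jR_0$, where $R_0=M^{100}L$. Let
\[
\bow(R)=\{g\in G:\ |g_{12}|\le1,\ \ |g_{11}-1|,|g_{22}-1|\le R^{-1},\ \ |g_{21}|\le R^{-2}\}.
\]
We identify this set with its lift through the identity of $\tilde G$. It has volume $\asymp R^{-3}$.

Discard the $t\in[0,T]$ for which some $y_i(t)$ has height greater than $M$. By \eqref{eq:nondiv} they have measure $O(T/M)$. We partition the remaining set into \emph{cells} of levels $j=0,1,\dots$, each level refining the previous one. Each cell of level $j$ will have base points $y_i^*$ such that
\begin{equation}\label{eq:cell}
y_i(t)=g_i(t)y_i^*,\qquad g_i(t)\in\bow(R_j),
\end{equation}
for all $t$ in the cell and $0\le i\le k$.

At level $0$ this can be done with $M^C$ cells, because the heights and $B$ are at most $M$. Given a cell of level $j$, subdivide it according to the position of
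\[
\bigl(g_{12},\ R_{j+1}(g_{22}-g_{11}),\ R_{j+1}^2g_{21}\bigr),\qquad g=g_i(t),\quad0\le i\le k,
\]
in a grid of small constant mesh. If $g,g'\in\bow(R_j)$ lie in the same box of the grid, then $g'g^{-1}\in\bow(R_{j+1})$. This follows by multiplying the matrices and using $g_{11}+g_{22}=2+O(R_j^{-2})$. So \eqref{eq:cell} holds at level $j+1$, with base points $y_i(t_0)$ for any $t_0$ in the new cell.

Call a cell of level $j+1$ \emph{light} if its measure is at most $\lambda^{-5}$ times that of its parent. Let $\mathcal T_j$ be the union of the light cells of level $j+1$. We claim that, for an absolute constant $j_0$,
\begin{equation}\label{eq:cover}
\Bigl|[0,T]\setminus\bigcup_{j<j_0}\mathcal T_j\Bigr|\ll T/M .
\end{equation}
Outside a set of measure $O(T/M)$, the level $0$ cell containing $t$ has measure at least $TM^{-C_2}$, with $C_2$ absolute. If such a $t$ lies in no $\mathcal T_j$ with $j<j_0$, then its cell of level $j_0$ has measure at least $TM^{-C_2}\lambda^{-5j_0}$.

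On the other hand, the image of $\bow(R_{j_0})y_i^*$ in $\mathsf X$ has a smooth majorant with integral $O(R_{j_0}^{-3})$ and norm $O(R_{j_0}^C)$. By $E$-equidistribution, every cell of level $j_0$ has measure
\[
\ll TR_{j_0}^{-3k}\le T\lambda^{-6j_0}.
\]
This is where we use $k\ge2$. The two bounds contradict each other if $j_0>C_2$, which proves \eqref{eq:cover}.

\smallskip
\emph{Step 3: the drift.} Fix $j<j_0$ and a cell $\mathcal C$ of level $j$, and put $S_j=\lambda M^3R_j$. For $g\in G$ we have
\[
u_sgu_{-s}=\begin{pmatrix}g_{11}+sg_{21}&p_g(s)\\g_{21}&g_{22}-sg_{21}\end{pmatrix},\qquad p_g(s)=g_{12}+(g_{22}-g_{11})s-g_{21}s^2 .
\]
Let $g\in\bow(R_j)$, $0\le s\le S_j$ and $0\le v\le L$. Then $p_g(s)\ll M^{20}$, and by the choice of $R_0$,
\[
u_{s+v}\,g\,u_{-s-v}=\bigl(1+O(M^{-70})\bigr)\,u_{p_g(s)} .
\]
For $t,t'\in\mathcal C$ put $\tau_i(s)=p_{g_i(t')}(s)-p_{g_i(t)}(s)$. Conjugation by $u_{\tau_i(s)}$ magnifies errors by $O(M^{40})$, so \eqref{eq:cell} gives
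\begin{equation}\label{eq:drift}
\varphi_i\bigl(y_i(t'+s+v)\bigr)=\varphi_i\bigl(u_{\tau_i(s)}\,y_i(t+s+v)\bigr)+O(M^{-1}).
\end{equation}

The three terms of $p_{g_0(t)}$ are $O(1)$, $O(\lambda M^3)$ and $O(\lambda^2M^6)$ on $[0,S_j]$. We can therefore split $\mathcal C$ into $O(\lambda^3M^{12})$ \emph{pieces} such that $|\tau_0|\le1/M$ on $[0,S_j]$ whenever $t$ and $t'$ lie in the same piece.

Call $t,t'\in\mathcal C$ \emph{neighbors} if, for every $i$, the linear and quadratic coefficients of $\tau_i$ have absolute values at most $R_{j+1}^{-1}$ and $R_{j+1}^{-2}$. The neighbors of a given $t$ meet $O(1)$ cells of level $j+1$. Those lying in $\mathcal T_j$ therefore have measure $O(\lambda^{-5}|\mathcal C|)$.

Suppose that $t$ and $t'$ lie in the same piece and are not neighbors. Then $\sup_{[0,S_j]}|\tau_i|\gg M^3$ for some $i$, and necessarily $i\ge1$. Since $\tau_i$ has degree at most $2$, we have $|\tau_i(s)|\ge M$ for all but a proportion $O(1/M)$ of $s\in[0,S_j]$. For such $s$, if $t+s$ is good, then \eqref{eq:drift} and Lemma~\ref{lem:mixing} give
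\begin{equation}\label{eq:orth}
\mathcal K_s(t,t'):=\Bigl|\frac1L\int_0^L\Psi(t+s+v)\overline{\Psi(t'+s+v)}\,dv\Bigr|\ll M^{-1/4}.
\end{equation}

\smallskip
\emph{Step 4: almost orthogonality.} Let $\mathcal D$ be the intersection of a piece with $\mathcal T_j$. By \eqref{eq:drift}, the function $v\mapsto\varphi_0(y_0(t+s+v))$ is independent of $t\in\mathcal D$ up to $O(1/M)$. Remove the absolute value in $\mathcal A(t+s)$ with a unimodular factor depending on $t$ and $s$, integrate over $t$, and apply the Cauchy--Schwarz inequality in $v$. This gives
\[
\int_{\mathcal D}\mathcal A(t+s)\,dt\ll\Bigl(\iint_{\mathcal D\times\mathcal D}\mathcal K_s(t,t')\,dt\,dt'\Bigr)^{1/2}+\frac{|\mathcal D|}M .
\]
Let $\mathcal A_j(t)$ be the mean of $\mathcal A$ on $[t,t+S_j]$, and let $\mathcal B_j(t)$ be the proportion of this interval that is not good. Average over $s$. Using \eqref{eq:orth} where it applies, and $\mathcal K_s\le1$ elsewhere, we get
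\[
\int_{\mathcal D}\mathcal A_j\ll|\mathcal D|M^{-1/8}+\bigl(\lambda^{-5}|\mathcal C||\mathcal D|\bigr)^{1/2}+\Bigl(|\mathcal D|\int_{\mathcal D}\mathcal B_j\Bigr)^{1/2}.
\]
Summed over the pieces of $\mathcal C$, the middle term is $\ll|\mathcal C|(\lambda^{-2}M^{12})^{1/2}=|\mathcal C|/M$. By Step 1, $\int_0^T\mathcal B_j\ll T/M$. Summing over all pieces and cells gives
\[
\int_{\mathcal T_j}\mathcal A_j\ll TM^{-1/8}.
\]

Let $\mathcal Z$ be the closed set of $t\in[0,T]$ with $\min_{j<j_0}\mathcal A_j(t)\le M^{-1/16}$. By \eqref{eq:cover}, its complement has measure $O(TM^{-1/16})$. Take the first point $t$ of $\mathcal Z$, and an interval $[t,t+S_j)$ on which $\mathcal A$ has mean at most $M^{-1/16}$. Repeat with the first point of $\mathcal Z$ not yet covered. This covers $\mathcal Z$ by disjoint intervals in $[0,2T]$, and so $\int_0^T\mathcal A\ll TM^{-1/16}$.
\end{proof}

\begin{coro}\label{cor:three}
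If $E$ is large and every pair among $l_1,l_2,l_3$ is $E$-equidistributed, then $(l_1,l_2,l_3)$ is $E^\kappa$-equidistributed.
\end{coro}

\begin{proof}
Write each test function as a constant plus a function of mean zero. The hypothesis covers the terms with a constant factor. Proposition~\ref{prop:drift}, with $k=2$, $\psi=1$ and $h=0$, covers the remaining term.
\end{proof}

\section{The contribution of the cusp}\label{sec:cusp}

In this section $W=f_1\otimes f_2$, with real $f_i\in C_c^\infty(0,\infty)$. Thus $F(x)=S_{f_1}(\alpha x)S_{f_2}(\beta x)$. Put
\[
F^H(x)=S^H_{f_1}(\alpha x)\,S^H_{f_2}(\beta x).
\]
By \eqref{eq:theta} and \eqref{eq:nondiv}, for every $Y\ge1$,
\begin{equation}\label{eq:L2}
\int_{-Y}^Y\bigl(|F^\flat|^2+|F^H|^2\bigr)\ll YT\log T .
\end{equation}

\begin{lemma}\label{lem:cusp}
Let $1\le Y\le T$, and let $H\le T^{1/4}$ be large. Then for every $\epsilon>0$,
\[
\int_{-Y}^Y|F^\flat-F^H|^2\ll YT^{1+\epsilon}H^{-1/(2A)}.
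\]
\end{lemma}

\begin{proof}
We begin with small $x$. By Poisson summation,
\[
S_f(y)=\sqrt T\sum_{j\in\Z}\int f(s)\,e(yTs^2-j\sqrt Ts)\,ds .
\]
If $|y|\sqrt T$ is less than a small constant, the terms $j\ne0$ are negligible by repeated integration by parts. Hence there is $c>0$ such that $F^\flat(x)$ is negligible for $|x|\le cT^{-1/2}$. Also, $T\hat\rho(Tx)$ is negligible for $|x|\ge T^{-3/4}$, while $F^H(x)=0$ for $|x|\le T^{-3/4}$ by \eqref{eq:height}. It follows that, up to a negligible term, $|F^\flat-F^H|\le|F|\one_{\mathcal X}$, where
\[
\mathcal X=\bigl\{x:\ cT^{-1/2}\le|x|\le Y,\ \ \max(\hgt_T(\alpha x),\hgt_T(\beta x))>H\bigr\}.
\]

Split $\mathcal X$ into $O(\log^2T)$ sets on which $\hgt_T(\alpha x)\asymp H_1$ and $\hgt_T(\beta x)\asymp H_2$. Fix one of them. Then $H_1H_2\gg H$, and $|F|^2\ll T(H_1H_2)^{1/2}$ by \eqref{eq:theta}. For each $x$ in this set there are reduced fractions $a_i/q_i$ with
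\begin{equation}\label{eq:approx}
\begin{gathered}
q_i\ll(T/H_i)^{1/2},\\
|q_1\alpha x-a_1|\ll(TH_1)^{-1/2},\qquad|q_2\beta x-a_2|\ll(TH_2)^{-1/2}.
\end{gathered}
\end{equation}
A given pair of fractions confines $x$ to two intervals. The geometric mean of their lengths is $\ll(q_1q_2T)^{-1/2}(H_1H_2)^{-1/4}$. So the pair contributes
\begin{equation}\label{eq:each}
\ll T^{1/2}(H_1H_2)^{1/4}(q_1q_2)^{-1/2}\ll\frac T{q_1q_2}
\end{equation}
to the integral of $|F|^2$.

Put $v_1=a_1q_2$ and $v_2=a_2q_1$. Eliminating $x$ from \eqref{eq:approx} gives
\begin{equation}\label{eq:bohr}
|\beta v_1-\alpha v_2|\ll(H_1H_2)^{-1/2}\ll H^{-1/2}.
\end{equation}
If one of the $v_i$ vanished, then both would, since $H$ is large. Then \eqref{eq:approx} would give $x\ll(TH)^{-1/2}$, which is impossible for $x\in\mathcal X$. So $v_1v_2\ne0$.

By \eqref{eq:dioph}, distinct integer solutions of \eqref{eq:bohr}, including the zero solution, are $\gg H^{1/(2A)}$ apart. If $q_1q_2\asymp Z$, then $v_i\ll YZ$, so there are $O(YZH^{-1/(2A)})$ choices for $(v_1,v_2)$. By the divisor bound, each comes from $O(T^\epsilon)$ pairs of fractions. Multiplying by \eqref{eq:each} and summing over dyadic $Z$, $H_1$ and $H_2$ proves the lemma.
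\end{proof}

\section{Proof of Theorem~\ref{thm:integral}}\label{sec:final}

We use four parameters
\[
R_1=T^{\delta_1},\qquad R_2=T^{\delta_2},\qquad H=T^{\delta_3},\qquad P=T^{\delta_0}.
\]
The exponents are chosen in this order, each sufficiently small in terms of $A$ and the previous ones.

By bilinearity it is enough to treat the case where the first factor $F^\flat$ has weight $f_1\otimes f_2$ and the second has weight $f_3\otimes f_4$. In the main term, $\norm W_2^2$ is then replaced by $\int f_1f_3\int f_2f_4$.

Apply \eqref{eq:L2} and Lemma~\ref{lem:cusp} with $Y=P^2$. By the Cauchy--Schwarz inequality, replacing both factors $F^\flat$ with $F^H$ costs $O(P^2T^{1+\epsilon}H^{-1/(4A)})$. This is $O(TP^{-10})$ if $\delta_0$ is small enough.

Divide the range of integration into $O(P)$ intervals $[n,n+1]$. Fix one of them, and put
\begin{align*}
l_1(x)&=|\alpha|(\sigma(x+n)+b),&l_3(x)&=|\alpha|(x+n),\\
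l_2(x)&=|\beta|(\sigma(x+n)+b),&l_4(x)&=|\beta|(x+n).
\end{align*}
Let $c_i$ be the slope of $l_i$. Since $S_f^H(-y)=\overline{S^H_f(y)}$ if $\chi_H$ is chosen symmetric under $x\mapsto-x$, which we may assume, \eqref{eq:zl} shows that the integral over $[n,n+1]$ equals $Te(hn)I_n$, where
\[
I_n=\int_0^1\psi(x+n)\,e(hx)\prod_{i=1}^4\varphi_i(a(T)u_xz_{l_i})\,dx .
\]
Here $\varphi_i$ is $\Theta^H_{f_i}(a(c_i)\,\cdot)$ or its complex conjugate, and exactly one function in each of the pairs $(\varphi_1,\varphi_3)$ and $(\varphi_2,\varphi_4)$ is conjugated. Each $\varphi_i$ is odd and has norm $O(H^{1/4})$. It suffices to evaluate $I_n$ with an error $O(P^{-11})$.

If $i\in\{1,3\}$ and $j\in\{2,4\}$, then $c_i/c_j$ is $|\alpha/\beta|$ times one of $1$, $\sigma$, $\sigma^{-1}$. For small $\delta_1$, condition \eqref{eq:dioph} rules out the second alternative of Lemma~\ref{lem:pair} with $R=R_1$. Therefore
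\begin{equation}\label{eq:mixed}
(l_i,l_j)\text{ is $R_1^\kappa$-equidistributed for }i\in\{1,3\},\ j\in\{2,4\}.
\end{equation}

\subsection*{The case $b=0$}
Write $\sigma=d_2/d_1$ in lowest terms. We have $z_{l_1}=z_{l_3}a(\sigma)^{-1}$ and $z_{l_2}=z_{l_4}a(\sigma)^{-1}$. The product in $I_n$ is therefore $\Xi_1(a(T)u_xz_{l_3})\,\Xi_2(a(T)u_xz_{l_4})$, where
\[
\Xi_i(g)=\varphi_i\bigl(ga(\sigma)^{-1}\bigr)\,\varphi_{i+2}(g).
\]
By \eqref{eq:level}, these are functions on $G/\Gamma(4d_1d_2)$, a cover of $\mathsf X$ of degree at most $P^C$. Their norms are $O(H^{1/2})$.

To find the mean $\mu_i$ of $\Xi_i$, keep $H$ and $\sigma$ fixed and average over the closed horocycle $\{a(T')u_xz_{l_{i+2}}\}$. These horocycles equidistribute as $T'\to\infty$ \cite{Sarnak}. By \eqref{eq:theta} and \eqref{eq:nondiv}, removing the cutoffs $\chi_H$ changes the average by $O(H^{-1/2})$. Without the cutoffs, the average is
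\[
T'^{-1/2}\sum_{\sigma m^2=m'^2}f_i\bigl(m/\sqrt{T'}\bigr)\,f_{i+2}\bigl(m'/\sqrt{T'}\bigr).
\]
The sum is empty if $\sigma$ is not a square. Hence
\[
\mu_i=\one_{\sigma=1}\int f_if_{i+2}+O(H^{-1/2}).
\]

Now write
\[
\Xi_1\otimes\Xi_2=\mu_1\mu_2+(\Xi_1-\mu_1)\otimes\Xi_2+\mu_1\otimes(\Xi_2-\mu_2),
\]
and apply Lemma~\ref{lem:cover} to the last two terms, using \eqref{eq:mixed} for $(l_3,l_4)$. We obtain
\begin{multline*}
I_n=\one_{\sigma=1}\int f_1f_3\int f_2f_4\int_0^1\psi(x+n)e(hx)\,dx\\
+O\bigl(H^{-1/2}+P^CHR_1^{-\kappa}\bigr).
\end{multline*}
The error is $O(P^{-11})$, and summing over $n$ gives the theorem in this case.

\subsection*{The case $b\ne0$}
We have $l_1=\sigma l_3+|\alpha|b$ and $l_2=\sigma l_4+|\beta|b$, where $P^{-1}\le|b|\le P$. Suppose that $|\alpha|b$ and $|\beta|b$ were both within $R_1^C/T$ of fractions with denominator at most $R_1$. Then $\alpha/\beta$ would be within $R_1^C/T$ of a fraction with denominator at most $R_1^C$, contrary to \eqref{eq:dioph}. By Lemma~\ref{lem:pair} and symmetry, we may assume that $(l_2,l_4)$ is $R_1^\kappa$-equidistributed. We now apply Lemma~\ref{lem:pair} to $(l_1,l_3)$ with $R=R_2$.

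Suppose first that $(l_1,l_3)$ is $R_2^\kappa$-equidistributed. By \eqref{eq:mixed} and Corollary~\ref{cor:three}, the triple $(l_1,l_2,l_3)$ is $R_2^\kappa$-equidistributed, with a smaller $\kappa$. Apply Proposition~\ref{prop:drift} with $k=3$, taking $\varphi_4$ as the extra factor. This gives
\[
I_n\ll HR_2^{-\kappa}.
\]

Otherwise $|\alpha|b=\tau_0+\theta/T$, where $\tau_0$ is a fraction with denominator at most $R_2$ and $|\theta|\le R_2^C$. Put $\gamma=a(\sigma)^{-1}u_{\tau_0}$. Then
\[
a(T)u_xz_{l_1}=u_{\theta/c_1}\,a(T)u_xz_{l_3}\,\gamma .
\]
So the product of the first and third factors is $\varphi_0(a(T)u_xz_{l_3})$, where
\[
\varphi_0(g)=\varphi_1(u_{\theta/c_1}\,g\,\gamma)\,\varphi_3(g).
\]
This function has norm $O(H^{1/2}R_2^C)$, and it is right invariant under $\tilde\Gamma\cap\gamma\tilde\Gamma\gamma^{-1}$. That group has index at most $R_2^C$ in $\tilde\Gamma$, because $\gamma$ is proportional to an integer matrix with entries at most $R_2^C$. Apply Proposition~\ref{prop:drift} with $k=2$ to the pair $(l_2,l_4)$, taking $\varphi_0$ as the extra factor. This gives
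\[
I_n\ll HR_2^CR_1^{-\kappa}.
\]

In both situations $I_n\ll P^{-11}$ by the choice of exponents. This proves Theorem~\ref{thm:integral}. \qed

\end{document}
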